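\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gen}{gen}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
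\numberwithin{equation}{section}

\title{The tautological Chow rings of moduli of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the tautological Chow groups of the moduli space of quasi-polarized K3 surfaces, for every degree of the polarization and in every codimension other than $9$, $10$ and $11$. Their dimensions are sums of dimensions of spaces of Siegel cusp forms of weight $21/2$, they inject into cohomology, and all relations in them can be read off from one Eisenstein series. Poincar\'e duality and the hard Lefschetz theorem hold modulo an ideal concentrated in the three remaining codimensions. In codimensions $17$, $18$ and $19$ the result gives the conjecture of Oprea and Pandharipande.
\end{abstract}
\maketitle

\section{Introduction}
Since Mumford's work on $\mathcal M_g$, the basic questions about the Chow ring of a moduli space have concerned its tautological subring. One wants to know where it vanishes, whether it satisfies Poincar\'e duality, whether it injects into cohomology, and what its relations are. For smooth curves, duality was recently shown to fail \cite{Pix}. For K3 surfaces, the tautological ring was introduced in \cite{MOP}, and Pandharipande--Yin \cite{PY} proved that Noether--Lefschetz loci generate it.

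Complete computations are scarce. For elliptic K3 surfaces with a section, the rational Chow ring is Gorenstein \cite{CK}, and Canning--Di Lorenzo--Inchiostro \cite{CDI} found a presentation over the integers. For K3 surfaces of degree two, Canning--Oprea--Pandharipande \cite{COP} showed that duality fails by a single class of codimension $9$. These computations start from explicit equations for the surfaces. No such description is available in large degree, where the moduli space is of general type \cite{GHS}.

Here we treat all degrees at once. Let $\cF_{2\ell}$ be the $19$-dimensional moduli space of complex quasi-polarized K3 surfaces $(X,H)$ of degree $2\ell$, and let $\lambda$ be its Hodge class. For a lattice $\Lambda\ni H$, the Noether--Lefschetz locus $\cF_\Lambda\to\cF_{2\ell}$ parametrizes surfaces with a primitive embedding $\Lambda\hookrightarrow\operatorname{Pic}(X)$. By the \emph{tautological ring} we mean the span
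\[ R^*\subset \CH^*(\cF_{2\ell})_\bQ \]
of the classes $\lambda^i[\cF_\Lambda]$. As in Kudla's theory of special cycles, all embeddings of $\Lambda$ in the K3 lattice are taken together. The embedding is unique if $\Lambda$ has rank at most $10$; in higher rank we make no claim about the individual components of $\cF_\Lambda$.

Let $S_r$ be the space of Siegel cusp forms of genus $r$ and weight $21/2$ for the Weil representation of the lattice $\langle2\ell\rangle$, with $S_0=\bC$. The main theorem reads as follows; Theorem \ref{thm:main} is a sharper form of it.

\begin{theorem}\label{main}
Let $\ell\geq1$, and put
\[ b_n=\sum_{0\leq r\leq\min(n,\,17-n)}\dim S_r .\]
\begin{enumerate}
\item For $n\neq9,10,11$ we have $\dim R^n=b_n$, and the cycle class map $R^n\to H^{2n}(\cF_{2\ell},\bQ)$ is injective. In particular $R^{17}=\bQ\lambda^{17}$ and $R^{18}=R^{19}=0$.
\item Let $\sN^n\subset R^n$ be the kernel of the pairing $R^n\times R^{17-n}\to R^{17}$. Then $\sN^n=0$ for $n\neq9,10,11$.
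\item For $n\leq8$, multiplication by $\lambda^{17-2n}$ is an isomorphism $R^n\to R^{17-n}/\sN^{17-n}$. The Gorenstein ring $R^*/\sN^*$ has Betti numbers $b_0,\dots,b_{17}$.
\end{enumerate}
\end{theorem}

The last sentence of (1) is the conjecture of Oprea and Pandharipande for $\cF_{2\ell}$ (see \cite{PY} and \cite[Conjecture 1.1]{CK}). Petersen \cite{Pet} had proved the vanishing in cohomology, and van der Geer--Katsura \cite{GK} had shown that $\lambda^{17}\neq0$. The formula for $\dim R^n$ was known for $n=1$ \cite{Bru} and $n=2$ \cite{KZ,BZ}. Bruinier--Zuffetti \cite{BZ} also matched the Lefschetz decomposition of special cycles with the decomposition of Siegel modular forms for $n\leq5$. We do not determine the ideal $\sN^*$, but we give generators for it in Section \ref{sec:cases}.

The relations can be written down. The group $R^n$ is spanned by special cycles $Z(T,\mu)$, where $T$ is a positive semidefinite $n\times n$ matrix and $\mu\in(\bZ/2\ell)^n$. Let $e(T,\mu)$ be the Fourier coefficients of the Siegel Eisenstein series of genus $17$ and weight $21/2$ for the Weil representation.

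\begin{theorem}\label{explicit}
Let $n\leq17$ with $n\neq9,10,11$, and let $x=\sum_ic_iZ(T_i,\mu_i)\in R^n$.
\begin{enumerate}
\item We have $x=0$ if and only if, for every index $(T',\mu')$ of genus $17-n$,
\[ \sum_i c_i\sum_B e\left(\begin{pmatrix}T_i&B\\ {}^tB&T'\end{pmatrix},(\mu_i,\mu')\right)=0 .\]
\item For $n\leq8$, the dual of $R^n\otimes\bC$ is the space $M_n^0$ of Siegel modular forms defined in Section \ref{subsec:basic}. Thus every relation is a consequence of modularity.
\end{enumerate}
\end{theorem}

The proof starts from the modularity of special cycles \cite{BR}, which turns a linear form on $R^n$ into a Siegel modular form of genus $n$. We show that a cusp form cannot be an iterated constant term of such a form in large genus unless its $L$-function vanishes at a certain point. We then show that the non-tempered part of the Arthur parameter of a form in $S_r$ has level one, \emph{whatever $\ell$ is}. By a theorem of Chenevier--Lannes, only three elliptic modular forms can then produce the zeros in question outside the central point.

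Several ideas come from earlier work. The image of the Siegel operator in small weight and level one was studied by Weissauer \cite{Wei}; see also \cite{DI,CT}. Kudla \cite{Kud} expressed intersections of special cycles through pullbacks of Eisenstein series. The Rallis inner product formula was applied to special divisors in \cite{BF}, and Arthur's classification to $\cF_{2\ell}$ in \cite{BLMM}. We use that classification \cite{Art} for split odd orthogonal groups. The results on which it was conditional are supplied by the preprints \cite{AGIKMS,HD}.

\subsection*{Structure of the paper}
Section \ref{sec:moduli} translates linear forms on $R^n$ into chains of modular forms.

Section \ref{sec:local} contains two local results that deal with the primes dividing $2\ell$. In Section \ref{sec:cusp} they are used to control the $L$-functions and theta lifts of the forms in $S_r$.

In Section \ref{sec:relations} we bound the length of a chain and deduce Theorems \ref{main} and \ref{explicit}.

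Section \ref{sec:cases} discusses the three middle codimensions and the case $\ell=1$.

\section{Moduli of K3 surfaces and Siegel modular forms}\label{sec:moduli}
This section fixes notation, recalls the modularity of special cycles, and produces generators for $R^n$ indexed by cusp forms (Lemma \ref{lm:generators}).

\subsection{Basic notation}\label{subsec:basic}
Fix $\ell$ and put $k=21/2$. For $t\geq8$ let
\[ L_t=\langle2\ell\rangle\oplus E_8^{2}\oplus U^{t-8},\qquad V_t=L_t\otimes\bQ,\qquad H_t=\mathrm O(V_t). \]
The $V_t$ form a Witt tower, and $V_t$ has signature $(t+9,t-8)$. For every prime $p$ we have $L_t\otimes\bZ_p\simeq\langle2\ell\rangle\oplus U^t$. The discriminant group is $D=\bZ/2\ell$. For a tuple $x$ of vectors we put $Q(x)=\frac12((x_i,x_j))$. Up to sign, $L_{10}$ is the primitive cohomology lattice of our surfaces, and we write $V=V_{10}$.

Let $G_n=\mathrm{Mp}_{2n}$. Let $\omega$ be the Weil representation of $G_n\times H_t$ on $\cS(V_t(\bA)^n)$ for the standard additive character $\mathbf e$, with theta kernel $\theta(g,h;\varphi)$. Parameters, $L$-functions and parabolic induction for $G_n$ are normalized using the character $x\mapsto\mathbf e(\ell x)$. This absorbs the discriminant of $V_t$, so no quadratic twist appears in the theta correspondence. We write $[G]=G(\bQ)\backslash G(\bA)$. We write $\iota:G_n\times G_r\to G_{n+r}$ for the doubling map, which on Siegel spaces is $(\tau,\tau')\mapsto\operatorname{diag}(\tau,-\bar\tau')$.

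For $\mu\in D^n$ let $\varphi_\mu$ be the characteristic function of $\mu+\widehat L_t^{\,n}$. These functions span a representation $\varrho_n=\bigotimes_p\varrho_{n,p}$ of the preimage $K_n$ of $\Sp_{2n}(\widehat\bZ)$, which does not depend on $t$.

Let $\mathcal H_n$ be the space of automorphic forms on $G_n$ that have scalar weight $k$ and are killed by $\fp^-$. We identify them with holomorphic functions on the Siegel space $\bH_n$. Then $M_n=\Hom_{K_n}(\varrho_n,\mathcal H_n)$ is the space of vector-valued modular forms $f=(f_\mu)$, and $S_n\subset M_n$ is the space of cusp forms. Let $M^0_n\subset M_n$ consist of the forms whose coefficient at $(T,\mu)$ vanishes whenever some $y\in\bZ^n$ has $Ty=0$ and $\mu y\neq0$. The Siegel operator $\Phi:\mathcal H_n\to\mathcal H_{n-1}$ sends the \emph{first} diagonal entry of $\tau$ to $i\infty$.

There is an orthogonal decomposition $S_r=\bigoplus S_r[\pi]$ over isomorphism classes of cuspidal representations of $G_r$. If $S_r[\pi]\neq0$, then $\pi_\infty$ is the lowest weight module of weight $k$, which is the theta lift of the trivial representation of the compact group $\mathrm O(21)$. Moreover $\pi_p$ is unramified for $p\nmid2\ell$. We write $L(s,\pi)$ for the standard $L$-function with the factors at $2\ell\infty$ omitted.

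We need some archimedean Schwartz functions. Split $V_t(\bR)$ into definite subspaces $V^+\oplus V^-$. The Fock model attaches to a polynomial $P$ in $z_1,\dots,z_n\in V^+_\bC$ a function $\varphi[P]$ on $V_t(\bR)^n$, the product of the Gaussian with a Hermite polynomial. It has the following properties.
\begin{itemize}
\item[(F1)] The maximal compact subgroup $\widetilde U(n)$ acts on $P$ by the natural action twisted by $\det^{17/2}$.
\item[(F2)] The basis elements $X_{ij}=X_{ji}$ of $\fp^+=\operatorname{Sym}^2\bC^n$ act on $P$ as multiplication by $(z_i,z_j)$.
\item[(F3)] Let $P$ be homogeneous in $z_1$, and let $P'$ be its Gaussian average over $z_1\in V^+$. The restriction of $\varphi[P]$ to $x_1=0$ is $\varphi[P']$ times a nonzero constant depending only on the degree.
\end{itemize}
The average of the Gram determinant $\det((z_i,z_j))$ over $z_1$ is $t+10-n$ times the Gram determinant of the other vectors. So for $n\leq t+9$ the Gram determinant gives a function of weight $k$ which is nonzero at the origin. Let $\varphi^{(n)}$ be its multiple with value $1$ there.

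The function $g\mapsto\omega(g)(\varphi^{(n)}\otimes\varphi_\mu)(0)$ extends to a standard section of the degenerate principal series, and this section is the same for all $t$. We use $t$ as the complex parameter. The associated Siegel Eisenstein series is denoted by $\bE_n(g,t)=(E_{n,\mu}(g,t))_\mu$.

\subsection{Noether--Lefschetz cycles}
By the Torelli theorem, $\cF_{2\ell}$ is the quotient of the period domain of $V$ by the group $\Gamma$ of isometries of $L_{10}$ acting trivially on $D$. Let $K\subset H_{10}(\bA_f)$ be the corresponding compact open subgroup.

Suppose that $x\in V^n$ spans a positive definite subspace of dimension $i$. Take the period domain of $x^\perp$ modulo the stabilizer of $x$, push its class forward to $\cF_{2\ell}$, and multiply by $(-\lambda)^{n-i}$. Call the result $Z(x)$. For a $K$-invariant $\varphi\in\cS(V(\bA_f)^n)$ put
\[ \phi_n(\tau,\varphi)=\sum_{x\bmod\Gamma}\varphi(x)Z(x)\,e^{2\pi i\tr(Q(x)\tau)}, \]
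and extend the definition to all $\varphi$ by averaging over $K$. The coefficients of $\phi_n(\tau,\varphi_\mu)$ are the cycles $Z(T,\mu)$. They span $R^n$, as one sees by sorting the $x$ according to the primitive lattice they generate and applying M\"obius inversion.

By \cite{BR}, in the adelic formulation of \cite{YZZ}, the map $\varphi\mapsto\phi_n(\cdot,\varphi)$ takes values in $\mathcal H_n\otimes\CH^n(\cF_{2\ell})$ and is $G_n(\bA_f)$-equivariant. For $K$-invariant functions one has \cite[Theorem 1.1]{YZZ}
\begin{equation}\label{eq:product}
\phi_{n+n'}(\operatorname{diag}(\tau,\tau'),\varphi\otimes\varphi')=\phi_n(\tau,\varphi)\,\phi_{n'}(\tau',\varphi').
\end{equation}
In particular $R^*$ is a finite-dimensional ring. Directly from the definition, $\Phi\phi_n(\varphi)=-\lambda\,\phi_{n-1}(\varphi(0,\cdot))$.

\subsection{Chains of modular forms}
\begin{Def}
A \emph{chain of length} $n\leq19$ is a sequence of $G_i(\bA_f)$-equivariant maps $F_i:\cS(V(\bA_f)^i)\to\mathcal H_i$, for $0\leq i\leq n$, such that $\Phi F_i(\varphi)=F_{i-1}(\varphi(0,\cdot))$. Put $\bF_i=(F_i(\varphi_\mu))_\mu\in M_i$. If some $\bF_i$ is nonzero, the least such index $r$ is the \emph{rank} of the chain. Then $\bF_r\in S_r$, and we say that $\pi$ \emph{occurs} in the chain if $\bF_r$ has a nonzero component in $S_r[\pi]$.
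\end{Def}

A linear form $\xi$ on $\CH^n(\cF_{2\ell})_\bC$ defines the chain $F_i=\xi((-\lambda)^{n-i}\phi_i)$. For $f\in S_r$, let $z(f)\in R^r_\bC$ be the Petersson product of $(\phi_r(\varphi_\mu))_\mu$ with $f$. Put $P^r=z(S_r)$.

\begin{Lemma}\label{lm:generators}
If $\xi$ is nonzero on $R^n$, then its chain has a rank $r$, and $\xi$ is nonzero on $\lambda^{n-r}z(S_r[\pi])$ for every $\pi$ occurring in the chain. In particular $R^n_\bC=\sum_{r\leq n}\lambda^{n-r}P^r$.
\end{Lemma}
\begin{proof}
We have $\bF_n\neq0$, and $\xi((-\lambda)^{n-r}z(f))=\langle\bF_r,f\rangle$ for $f\in S_r$.
\end{proof}

\section{Representations of $p$-adic groups}\label{sec:local}
Throughout this section $p$ is any prime and all groups are taken over $\bQ_p$. We show that the doubling method gives an invertible operator (Proposition \ref{prop:invertible}). We then restrict the Arthur packets that can contain a vector of level $\ell$ (Proposition \ref{prop:packets}).

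\subsection{The doubling operator}
Suppose that $S_r[\pi]\neq0$, and let $E_p=\Hom_{K_{r,p}}(\varrho_{r,p},\pi_p)$. For $v\in E_p$ write $v_\mu=v(\varphi_\mu)$. We give $(L_t\otimes\bZ_p)^r$ volume one. For large $t$ the matrix coefficients of $\omega$ are integrable on $G_r$, and
\[ A_t(\varphi)=\sum_\mu\int_{G_r}\langle\varphi,\omega(g)\varphi_\mu\rangle\,\pi_p(g)v_\mu\,dg \]
defines an equivariant map $\cS(V_t(\bQ_p)^r)\to\pi_p$. Let $\cZ_p(t)v\in E_p$ be its restriction to $\varrho_{r,p}$. The matrix entries of $\cZ_p(t)$ are the local doubling zeta integrals of the sections defining $\bE_{2r}$. They are therefore rational functions of $p^{-t}$ \cite{Yam}. The next proof adapts the factorization found in B\"ocherer's work on pullbacks \cite{Boe}.

\begin{Prop}\label{prop:invertible}
If $\cZ_p$ has no pole at an integer $t_0\geq\max(r,8)$, then $\cZ_p(t_0)$ is invertible.
\end{Prop}
\begin{proof}
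Write $n(b)$ and $m(a)$ for the usual elements of the Siegel parabolic. Then $\omega(m(a))\varphi(x)=\chi(a)|\det a|^{t+1/2}\varphi(xa)$, where $\chi$ is a unitary genuine character independent of $t$. A nonzero Fourier coefficient of a holomorphic cusp form in $\pi$ gives a nondegenerate matrix $T$ and a functional $\mathcal W\neq0$ on $\pi_p$ with $\mathcal W\circ\pi_p(n(b))=\mathbf e(\tr bT)\mathcal W$. The functions $g\mapsto\mathcal W(\pi_p(g)v_\mu)$ are bounded, because cusp forms are.

Regard $T$ as a quadratic form on $\bQ_p^r$. Consider the pairs $\zeta=(M,\mu)$, where $M\subset\bQ_p^r$ is a lattice and $\mu:M\to D\otimes\bZ_p$ is a homomorphism with $Q\circ\mu\equiv T\bmod\bZ_p$. Order them by extension, and write $|\zeta|$ for the volume of $M$. Each pair has finitely many extensions, since $4\ell T$ is integral on $M$. Writing $M=a\bZ_p^r$, put
\[ \varphi_\zeta(x)=\varphi_\mu(xa),\qquad w_v(\zeta)=\chi(a)^{-1}\mathcal W(\pi_p(m(a))v_\mu). \]
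These do not depend on the choice of $a$. The expression defining $w_v$ vanishes when the congruence fails, as one sees by applying $n(b)$ with $b$ integral. By the Iwasawa decomposition and the irreducibility of $\pi_p$, the function $w_v$ therefore determines $v$.

Let $\Omega$ be the space of isometric embeddings $x:(\bQ_p^r,T)\to V_t(\bQ_p)$, with its natural measure. Each $x$ defines a pair $\zeta(x)$, whose lattice is the preimage of the dual of $L_t\otimes\bZ_p$. We have $\varphi_\zeta(x)=1$ exactly when $\zeta\leq\zeta(x)$. Let $\beta_t(\zeta)$ be the volume of the compact open set where $\zeta(x)=\zeta$. The representation densities $\int_\Omega\varphi_\zeta=\sum_{\zeta'\geq\zeta}\beta_t(\zeta')$ are Laurent polynomials in $p^{-t}$, so the $\beta_t(\zeta)$ are as well.

We claim that $\beta_t(\zeta)>0$ for integers $t\geq\max(r,8)$. Lift $\mu$ to a map $\tilde\mu$ from $M$ to the dual of $\langle2\ell\rangle\otimes\bZ_p$. Write the integral form $T-Q\circ\tilde\mu$ as $B(y,y)$, with $B$ an integral bilinear form. Then
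\[ y\longmapsto(\tilde\mu(y),\,y,\,B(y,\cdot))\in\langle2\ell\rangle^*\oplus M\oplus M^*\simeq\langle2\ell\rangle^*\oplus U^r \]
is an isometric embedding whose pair is $\zeta$. This proves the claim.

Now let $t$ be large. Write $g=n(b)m(a)\kappa$ with $\kappa\in K_{r,p}$ in the integral for $\mathcal W(A_t(\varphi_{\zeta_0}))$. The integrand, summed over $\mu$, does not depend on $\kappa$. The integral over $b$ replaces $\langle\varphi_{\zeta_0},\omega(n(b))\varphi_\zeta\rangle$ by $\int_\Omega\varphi_{\zeta_0}\varphi_\zeta$. For a suitable Haar measure we obtain
\[ |\zeta_0|^{-t-1/2}\,w_{\cZ_p(t)v}(\zeta_0)=\sum_{\zeta'\geq\zeta_0}\beta_t(\zeta')\sum_{\zeta\leq\zeta'}|\zeta|^{t-r-1/2}\,w_v(\zeta). \]
Both summations are undone by finite M\"obius inversions. For the outer sum this is clear. The inner sum runs over the sublattices of a lattice $M'$, and the M\"obius function is supported on those containing $pM'$.

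Thus $w_v(\zeta)$ is a finite linear combination of values of $w_{\cZ_p(t)v}$. Its coefficients are sums of Laurent polynomials in $p^{-t}$ divided by some $\beta_t(\zeta')$. This identity of rational functions holds for all large integers $t$, hence identically, and its coefficients are regular at $t_0$. So $\cZ_p(t_0)v=0$ forces $w_v=0$, and then $v=0$.
\end{proof}

\subsection{Arthur packets}
Let $\SO_{2j+1}$ be the split group of $\langle2\ell\rangle\oplus U^j$. It contains the group $\SO_{2j}$ of $U^j$. We write $\Jac_i$ for the normalized Jacquet module along the parabolic with Levi factor $\GL_i\times\SO_{2(j-i)+1}$. Call an irreducible representation of $\GL_i$ \emph{negative} if it is spherical and all exponents of its cuspidal support have real part at most $-1/2$. We allow $i=0$. The next lemma uses the mirabolic method of Roberts--Schmidt \cite{RS} and Tsai \cite{Tsa}.

\begin{Lemma}\label{lm:paramodular}
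Let $\sigma$ be an irreducible representation of $\SO_{2j+1}$ with a nonzero vector fixed by $\SO_{2j}(\bZ_p)$. Then some $\Jac_i\sigma$ has a constituent $\alpha\otimes\sigma_0$ with $\alpha$ negative and $\sigma_0$ generic.
\end{Lemma}
\begin{proof}
The restriction of $\sigma$ to $\SO_{2j}$ has an irreducible spherical subquotient $\sigma'$. A spherical representation embeds in the principal series of its antidominant character. The outer automorphism of $\SO_{2j}$ is inner in $\SO_{2j+1}$, so we may assume that all exponents of this character have real part at most $0$.

Let $N'$ be the unipotent radical of the Siegel parabolic of $\SO_{2j}$. Restricting functions in the principal series to the Levi factor $\GL_j$ does not kill the spherical vector. So the normalized Jacquet module $\sigma_{N'}\otimes|\det|^{-(j-1)/2}$ has an irreducible spherical subquotient $\alpha'$ whose exponents have real part at most $0$.

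The quotient of the Siegel parabolic of $\SO_{2j+1}$ by $N'$ is $\GL_j\ltimes\bQ_p^j$, the mirabolic subgroup of $\GL_{j+1}$. Apply the Bernstein--Zelevinsky filtration to $\sigma_{N'}$. Its derivatives are the Whittaker coinvariants of the modules $\Jac_i\sigma$ with respect to the orthogonal factor. Restricting to $\GL_j$, we find that $\sigma_{N'}\otimes|\det|^{-(j-1)/2}$ has a finite filtration with quotients
\[ \alpha|\det|^{1/2}\times\mathcal G_{j-i}. \]
Here $\mathcal G_{j-i}$ is the Gelfand--Graev representation of $\GL_{j-i}$, and $\alpha\otimes\sigma_0$ runs over the constituents of $\Jac_i\sigma$ with $\sigma_0$ generic. The twist comes from the three modulus characters:
\[ \tfrac{2j-i}2-\tfrac{j-i}2-\tfrac{j-1}2=\tfrac12 .\]
One of these quotients has $\alpha'$ as a subquotient. Then $\alpha$ is spherical, and the cuspidal support of $\alpha|\det|^{1/2}$ is part of that of $\alpha'$. Hence $\alpha$ is negative.
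\end{proof}

Let $\psi$ be the local component of a global Arthur parameter of $\SO_{2j+1}$. It is a sum of terms
\[ \rho|\cdot|^e\boxtimes[a]\boxtimes[b], \]
with $\rho$ unitary supercuspidal and $|e|<1/2$. Here $[a]$ and $[b]$ are the irreducible representations of these dimensions of the Deligne and the Arthur $\mathrm{SL}_2$. The associated representation $I_\psi$ of $\GL_{2j}$ is the product of one Speh representation for each term. In Zelevinsky's classification this factor is $\langle\fs_1,\dots,\fs_a\rangle$, where $\fs_i$ is the segment of length $b$ beginning at $\rho|\cdot|^{e+(a-b)/2-i+1}$.

We use the following facts from endoscopy.
\begin{itemize}
\item[(E1)] There is a stable virtual representation $\eta_\psi$ whose twisted transfer is $I_\psi$. The sum of the members of the packet of $\psi$ with a given character of the component group is a linear combination of endoscopic transfers $\Tr(\eta_{\psi_1}\otimes\eta_{\psi_2})$ with $\psi=\psi_1\oplus\psi_2$ \cite[Theorem 2.2.1]{Art}. If some $e$ is nonzero, this follows by parabolic induction, and members may be reducible.
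\item[(E2)] Write $\sum_i\Jac_i\eta=\sum_\alpha\alpha\otimes\eta^\alpha$ with $\alpha$ irreducible. If $\eta$ is stable, then so is each $\eta^\alpha$. The Jacquet modules of $\Tr(\eta_1\otimes\eta_2)$ add up to $\sum(\alpha_1\times\alpha_2)\otimes\Tr(\eta_1^{\alpha_1}\otimes\eta_2^{\alpha_2})$. If a tilde denotes twisted transfer, the twisted Jacquet modules of $\tilde\eta$ add up to $\sum\alpha\otimes\widetilde{\eta^\alpha}\otimes\alpha^\vee$ \cite[\S6 and Appendix C]{Xu}.
\item[(E3)] Stable virtual representations are spanned by those induced from sums over essentially tempered $L$-packets, and transfer commutes with induction. A tempered packet has exactly one generic member, which is the one with trivial character \cite[\S2.2 and \S8.3]{Art}, \cite{Ato}.
\end{itemize}

For $\SO_5$, part (2) of the next proposition is close to a result of Schmidt \cite{Sch}.

\begin{Prop}\label{prop:packets}
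Let $\sigma$ be an irreducible constituent of a member of the packet of $\psi$.
\begin{enumerate}
\item If $\Jac_1\sigma$ has a constituent $|\cdot|^x\otimes\sigma_0$ with $x$ real, then $x=e+(a-b)/2$ for some term of $\psi$.
\item If $\sigma$ has a nonzero vector fixed by $\SO_{2j}(\bZ_p)$, then in every term with $b\geq2$ we have $a=1$, and $\rho$ is an unramified character.
\end{enumerate}
\end{Prop}
\begin{proof}
Consider a linear form on virtual representations that is nonnegative on irreducible ones and positive on $\sigma$. By (E1), it is nonzero on some $\Tr(\eta_{\psi_1}\otimes\eta_{\psi_2})$.

For (1), take the multiplicity of $|\cdot|^x\otimes\sigma_0$ in $\Jac_1$. By (E2) and the injectivity of twisted transfer, a Jacquet module of $I_{\psi_1}$ or $I_{\psi_2}$ begins with $|\cdot|^x$. The Jacquet modules of a Speh representation begin with the initial point of $\fs_1$. This proves (1).

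For (2), let $\gen$ be the linear form counting generic constituents. For stable $\eta_1,\eta_2,\eta$ we have
\[ \gen\Tr(\eta_1\otimes\eta_2)=\gen(\eta_1)\gen(\eta_2), \]
and $\gen(\eta)$ is the trace of the outer automorphism on the Whittaker coinvariants of $\tilde\eta$. Indeed, with Whittaker normalizations, all these numbers equal $1$ on the spanning set of (E3).

Take $\alpha$ as in Lemma \ref{lm:paramodular}, and use the linear form $\eta\mapsto\gen(\eta^\alpha)$. If $\alpha$ is a constituent of $\alpha_1\times\alpha_2$, then both $\alpha_i$ are negative. So (E2) gives negative $\alpha_1,\alpha_2$ with $\gen(\eta_{\psi_i}^{\alpha_i})\neq0$ for both $i$. Consequently $I_{\psi_i}$ has a Jacquet constituent $\alpha_i\otimes(\text{generic})\otimes\alpha_i^\vee$. By the geometric lemma, every Speh factor of $I_\psi$ has a Jacquet constituent $A\otimes B\otimes C$ with $A$ negative, $B$ generic and $C$ spherical.

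By \cite{KL}, such a constituent is obtained by cutting each $\fs_i$ into three consecutive, possibly empty, pieces. Each of the two cut points decreases strictly with $i$. The segments of a generic representation have length at most one. Those of a spherical representation are unramified and pairwise unlinked.

Suppose that $b\geq2$. Then $A$ or $C$ receives a nonempty piece, so $\rho$ is an unramified character. Suppose in addition that $a\geq2$. If $\fs_1$ contributed to $C$, then so would $\fs_2$, and the two pieces would be linked. Hence $A$ contains the first $b-1$ points of $\fs_1$. The last of these has exponent $e+(a+b)/2-2>-1/2$, contradicting the negativity of $A$.
\end{proof}

\section{Cusp forms of weight $21/2$}\label{sec:cusp}
Here we find the non-tempered part of the Arthur parameters of our cusp forms (Proposition \ref{prop:parameters}). From this we obtain their first theta lift in the tower $V_t$ (Proposition \ref{prop:theta}).

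Call a cuspidal representation $\pi$ of $G_r$, with $r\leq19$, \emph{relevant} if $S_r[\pi]\neq0$ and either $r\leq9$ or the finite part of $\pi$ is a quotient of $\cS(V(\bA_f)^r)$. A representation occurring in a chain is relevant, as one sees by composing $F_r$ with the Petersson projection.

\subsection{Arthur parameters}
We rely on four theorems.
\begin{itemize}
\item[(A)] (Gan--Ichino \cite[Theorem 1.1 and \S3.2]{GI}.) The representation $\pi$ has a parameter $\psi=\bigoplus\Pi_i[b_i]$ of dimension $2r$. Each $\Pi_i$ is a self-dual cuspidal representation of a general linear group, symplectic if $b_i$ is odd and orthogonal if $b_i$ is even. For $j>2r+1$, let $\sigma_v$ be the local theta lifts of $\pi$ to the split group $\SO_{2j+1}$. Then $\bigotimes\sigma_v$ occurs in the discrete spectrum, with parameter $\psi\oplus[2j-2r]$.
\item[(B)] (Chenevier--Lannes \cite[Theorem F]{CL}.) The algebraic cuspidal representations of the groups $\mathrm{PGL}_n$ over $\bQ$ of level one and motivic weight at most $18$ are $1$, $\Delta_{11}$, $\Delta_{15}$ and $\Delta_{17}$. Here $\Delta_w$ comes from the elliptic cusp form of weight $w+1$.
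\item[(C)] (Sun--Zhu \cite{SZ}.) Suppose that $\pi_v$ has nonzero theta lifts to two odd-dimensional spaces which have the same discriminant and are not Witt equivalent. Then their dimensions add up to at least $4r+4$.
\item[(D)] (Kudla--Rallis, Yamana \cite[\S\S9--10]{Yam}.) Suppose that $L(s,\pi)$ has a pole at a real point $s>1$. Then $\pi$ has a nonzero global theta lift to a quadratic space of odd dimension less than $2r$ with the same discriminant as $V$.
\end{itemize}

\begin{Prop}\label{prop:parameters}
Let $\pi$ be relevant. Then $r\leq11$, and the following hold.
\begin{enumerate}
\item Every summand of $\psi$ with $b\geq2$ is either $[2]$, or $\Delta_w[b]$ with $w\in\{11,15,17\}$, $b$ odd and $w+b\leq20$.
\item If $[2]$ is a summand, then $r\geq10$ and $\Delta_{17}[3]$ is also a summand. If $r=11$, then $[2]$ is a summand.
\item The function $L(s,\pi)$ is finite and nonzero at $s=\frac52,\frac72,\dots$. It is finite at $\frac32$, and nonzero there unless $\Delta_{17}[3]$ is a summand. It is entire if $r\leq9$.
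\end{enumerate}
\end{Prop}
\begin{proof}
Fix a prime $p$ and take $j$ large. By \cite{Li}, $\sigma_p$ is the quotient of $\omega\otimes\bar\pi_p$ by the radical of the form obtained by integrating matrix coefficients. On the vectors $\sum_\mu\varphi_\mu\otimes\bar v_\mu$ with $v\in E_p$, this form is given by $\cZ_p(j)$, which is invertible by Proposition \ref{prop:invertible}. These vectors are fixed by $\SO_{2j}(\bZ_p)$. By Proposition \ref{prop:packets}(2), every $\Pi_i$ with $b_i\geq2$ is unramified at $p$. So it has level one, and its central character, being quadratic, is trivial.

By the correspondence of infinitesimal characters, that of $\psi_\infty$ has eigenvalues $\pm(k-1),\dots,\pm(k-r)$. They lie in $\frac12+\bZ$ and have absolute value at most $19/2$. Hence each $\Pi_i$ is algebraic, and its motivic weight $w$ satisfies $w+b_i\leq20$. By (B), a summand with $b\geq2$ is either $\Delta_w[b]$ as in (1), or $[b]$ with $b$ even. The latter requires the eigenvalue $1/2$, hence $r\geq10$.

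Consider the factors of $L(s,\pi)$ at $s=\frac32,\frac52,\dots$. A summand with $b=1$ contributes a finite nonzero value. The summand $\Delta_w[b]$ contributes the values $L(s+i,\Delta_w)$ with $|i|\leq(b-1)/2$. These arguments are at least $-5/2$, so they lie to the right of the trivial zeros. By the Euler product, the functional equation and Deligne's bound for the omitted factors, only a central value can vanish. The central values for $w=11,15$ are positive, because $\Delta$ and $E_4\Delta$ are positive on the imaginary axis. So the only possible zero from these summands is that of $\Delta_{17}[3]$ at $s=3/2$.

Next we show that $L(s,\pi)$ has no pole at a real point $s>1$. A pole requires a summand $[b]$, so $r\geq10$. Let $V'$ be the space given by (D). At a finite place $\pi$ also lifts to $V$, and at infinity it lifts to the definite space of dimension $21$. Since $\dim V'+21<4r+4$, (C) shows that $V'$ is Witt equivalent to $V$ at every prime and has real signature $21$. The signature of $V$ is $17$. So $V'\oplus(-V)$ is split at every prime and has signature $4$. This is impossible, because by the product formula such a space has signature divisible by $8$.

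If $[b]$ is the largest summand of its kind, it contributes a pole at $s=(b+1)/2$, where the smaller ones are finite and nonzero. This pole must be cancelled. Hence $b=2$, and $\Delta_{17}[3]$ is a summand.

Finally, let $r\geq11$. By the unramified theta correspondence with $V$, the number $p^{r-21/2}$ is a Satake parameter of $\pi_p$ for almost all $p$. Summands with odd $b$ give exponents at distance less than $1/2$ from an integer. So this parameter comes from $[2]$, and $r=11$. All the assertions follow.
\end{proof}

\subsection{Doubling integrals}
Put $t_r=\max(8,2r-9)$ and $s_t=t-r+\frac12$. Note that $t_r\geq r$. For $f,f'\in S_r$ define
\[ B_t(f',f)=\int_{[G_r\times G_r]}\sum_{\mu,\mu'}E_{2r,(\mu,\mu')}(\iota(g,g'),t)\,\overline{f_\mu(g)}\,f'_{\mu'}(g')\,dg\,dg' .\]
The basic identity of the doubling method \cite{Yam} shows that distinct spaces $S_r[\pi]$ are orthogonal for $B_t$. The space $S_r[\pi]$ is a sum of copies of $\bigotimes_pE_p$. On it, $B_t$ is the Petersson product composed with a nonzero constant times
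\begin{equation}\label{eq:basic}
\frac{L(s_t,\pi)}{\prod_{i=1}^r\zeta^{(2\ell)}(2t-2r+2i)}\;\cZ_\infty(t)\bigotimes_{p\mid2\ell}\cZ_p(t).
\end{equation}
The archimedean factor is the integral of the scalar weight $k$ section against the matrix coefficient of the lowest weight vector. In the bounded model of $\bH_r$ it is
\[ \cZ_\infty(t)=\int_{1-w\bar w>0}\det(1-w\bar w)^{\frac{t+11}2-r-1}\,dw .\]
This converges and is positive for real $t>2r-11$.

\begin{Prop}\label{prop:doubling}
Let $\pi$ be relevant and let $t\geq t_r$ be an integer.
\begin{enumerate}
\item For every prime $p$, the doubling zeta integrals of $\pi_p$ against standard sections have no pole at $t$.
\item The form $B_t$ on $S_r[\pi]$ has no pole at $t$. It is nondegenerate if $L(s_t,\pi)\neq0$.
\end{enumerate}
\end{Prop}
\begin{proof}
Suppose that the local integrals have a pole. Their leading Laurent coefficient is a nonzero $G_r\times G_r$-invariant form, and it vanishes on sections supported on the open orbit. The Kudla--Rallis filtration by the remaining orbits \cite[\S3]{GT} then shows that $\pi_p$ is a quotient of $|\det_i|^{t-r+i/2}\rtimes\pi'$, for some $i\geq1$ and some irreducible $\pi'$. Equivalently, $\pi_p$ embeds in $|\det_i|^{-(t-r+i/2)}\rtimes\pi'$. Hence it embeds in a representation $|\cdot|^x\rtimes\pi''$ with
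\[ x=-s_t-i+1\in\tfrac12+\bZ .\]
Since $x<0$, Kudla's filtration \cite[Proposition 5.2]{AG} shows that $\Jac_1\sigma_p$ has a constituent beginning with $|\cdot|^x$, for every large $j$.

By Proposition \ref{prop:packets}(1), we have $x=e+(a-b)/2$ for a term of $\psi_p\oplus[2j-2r]$. We go through the possibilities in Proposition \ref{prop:parameters}. A term with $b=1$ gives a number greater than $-1/2$. A term coming from $\Delta_w[b]$ gives an integer. The term $[2]$ gives $-1/2$, but it requires $r\geq10$, and then $x\leq-3/2$. The term $[2j-2r]$ is excluded by taking $j$ large. This contradiction proves (1).

The value $L(s_t,\pi)$ is finite by Proposition \ref{prop:parameters}(3). So (2) follows from (1), formula \eqref{eq:basic} and Proposition \ref{prop:invertible}.
\end{proof}

\subsection{The first theta lift}
We recall the Rallis inner product formula. Let $t\geq r$, and suppose that the global theta lifts of $\pi$ to $H_{t'}$ vanish for $8\leq t'<t$. Then the lift to $H_t$ is cuspidal. Its Petersson products are a nonzero constant times the values at $t$ of the corresponding global doubling integrals. This is \cite[Theorem 1.2]{GQT}; see \cite{Yam} for the boundary case $t=r$ and for Weil's convergent range.

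For relevant $\pi$, let $t(\pi)$ be the least integer $t\geq t_r$ with $L(s_t,\pi)\neq0$.

\begin{Prop}\label{prop:theta}
Let $t=t(\pi)$. The theta lift of $\pi$ to $H_t$ is cuspidal. For $f'\in S_r[\pi]$ put
\[ f''_\mu(g)=\int_{[H_t]}\int_{[G_r]}\sum_{\mu'}\theta(\iota(g,g'),h;\varphi^{(2r)}\otimes\varphi_\mu\otimes\varphi_{\mu'})\,f'_{\mu'}(g')\,dg'\,dh .\]
If $f\in S_r$ has a nonzero component in $S_r[\pi]$, then $\langle f'',f\rangle\neq0$ for some $f'$.
\end{Prop}
\begin{proof}
Apply (C) at infinity to $V_{t'}$ and the definite space of dimension $21$. It shows that the lift to $H_{t'}$ vanishes for $t'<2r-9$.

Next let $t_r\leq t'<t$, so that $L(s_{t'},\pi)=0$. Then $s_{t'}\leq3/2$, which forces $r\leq10$. So $\pi_\infty$ is square integrable, and its doubling integrals converge at $t'$. The integrals at finite places have no pole, by Proposition \ref{prop:doubling}. Hence all global doubling integrals of $\pi$ vanish at $t'$. By induction on $t'$ and the inner product formula, the lift to $H_{t'}$ is zero. The lift to $H_t$ is therefore cuspidal.

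This argument applies to every automorphic realization of $\pi$, so by polarization the inner product formula holds on the whole isotypic space. It gives $\langle f'',f\rangle=cB_t(f',f)$ for $f\in S_r[\pi]$, with $c\neq0$. By Howe duality, $f''$ is orthogonal to the other isotypic components. We conclude by Proposition \ref{prop:doubling}(2).
\end{proof}

\section{Relations coming from theta series}\label{sec:relations}
In this section we bound the length of a chain (Proposition \ref{prop:length}) and then prove the main result (Theorem \ref{thm:main}). The argument is of Maass--Selberg type. Its model is the residue theorem, which shows that a holomorphic form of weight two for $\mathrm{SL}_2(\bZ)$ has no constant term.

\begin{Prop}\label{prop:length}
If $\pi$ occurs in a chain of rank $r$, then the length of the chain is less than $t(\pi)+10-r$.
\end{Prop}

For the proof we put
\[ t=t(\pi),\qquad m=t+10,\qquad n=m-r,\qquad d=n-r\geq1, \]
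and we suppose that the chain has length at least $n$. Let $F=\bF_n$ and $f=\bF_r$. Choose $f'$ as in Proposition \ref{prop:theta}, so that $\langle f'',f\rangle\neq0$.

\subsection{A divergence-free vector field}
The positive part $V^+$ of $V_t(\bR)$ has dimension $m-1$. So the signed maximal minors $q_i=(-1)^i\det(z_1,\dots,\widehat{z_i},\dots,z_m)$ satisfy $\sum_iq_iz_i=0$. Put $\varphi^{ij}=\varphi[q_iq_j]$. The vectors $\sum_{i\leq n}q_iz_i$ and $\sum_{i>n}q_iz_i$ are opposite, so they have the same square. By (F2) this says that
\begin{equation}\label{eq:cramer}
\sum_{i,j\leq n}X_{ij}\varphi^{ij}=\sum_{i,j>n}X_{ij}\varphi^{ij}.
\end{equation}
For $i,j\leq n$, $\mu\in D^n$ and $g\in G_n(\bA)$, define
\[ \Theta^{ij}_\mu(g)=\int_{[H_t]}\int_{[G_r]}\sum_{\mu'}\theta(\iota(g,g'),h;\varphi^{ij}\otimes\varphi_\mu\otimes\varphi_{\mu'})\,f'_{\mu'}(g')\,dg'\,dh .\]
The inner integral is a finite sum of products of a theta kernel for $G_n\times H_t$ with a cusp form on $H_t$. So the outer integral converges. Put
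\[ \eta^{ij}=\sum_\mu\Theta^{ij}_\mu\,\overline{F_\mu},\qquad \eta=\sum_{i,j\leq n}\eta^{ij}X_{ij}. \]
The $\eta^{ij}$ are invariant under $K_n$, and $\eta$ is invariant under $\widetilde U(n)$ by (F1). Thus $\eta$ is a complex vector field on $\mathcal A_n=\Sp_{2n}(\bZ)\backslash\bH_n$.

\begin{Lemma}\label{lm:divergence}
We have $\int_{\mathcal A_n}\eta(\chi)=0$ for every compactly supported Lipschitz function $\chi$.
\end{Lemma}
\begin{proof}
Under $\iota$, the elements $X_{ij}$ with $i,j>n$ act on the variable $g'$ through $\fp^-$, which kills $f'$. So \eqref{eq:cramer} and integration by parts in $g'$ give $\sum_{i,j\leq n}X_{ij}\Theta^{ij}_\mu=0$. Since $F$ is holomorphic, $X_{ij}\overline{F_\mu}=0$. Hence $\sum X_{ij}\eta^{ij}=0$, and we integrate by parts in $g$.
\end{proof}

\subsection{Computation of the flux}
Write $\tau=X+iY$ and $Y=b\,{}^tb$, where $b$ is an upper unitriangular matrix times $\operatorname{diag}(\sqrt{y_1},\dots,\sqrt{y_n})$. We evaluate functions on the group at $n(X)m(b)$. Let $\mathfrak S$ be a Siegel set. On it $X$ and the unitriangular matrix are bounded, and $y_1\gg\dots\gg y_n\gg y_{n+1}:=1$. The invariant measure is $\delta^{-1}\prod dy_l/y_l$ times Lebesgue measure in the bounded coordinates, where $\delta=\prod y_l^{n+1-l}$.

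Let $\tau_2\in\bH_r$ be the lower right block of $\tau$. For a small constant $c>0$, put
\[ u=y_1\cdots y_d,\qquad W=e^{-cy_{d+1}}\prod_{l<d}(y_l/y_{l+1})^{-l(d-l)/2}. \]

\begin{Lemma}\label{lm:asymptotics}
On $\mathfrak S$ we have $|\eta|\ll\delta W$. Moreover, there is a constant $c_1\neq0$ such that
\[ \eta(\log u)=c_1u^{(m+1)/2}\sum_\mu\bigl(f''_\mu\overline{f_\mu}\bigr)(\tau_2)+O(y_d^{-1}\delta W). \]
\end{Lemma}
\begin{proof}
The chain has rank $r$, so the Fourier coefficients of $F$ are supported on matrices of rank at least $r$. Such a matrix has a nonzero diagonal entry among the first $d+1$ when $r>0$. Hence $F\ll(\det Y)^{k/2}e^{-c'y_{d+1}}$ for some $c'>0$. The terms whose first $d$ diagonal entries vanish add up to $u^{k/2}f$, placed in the components with $\mu_1=\dots=\mu_d=0$. The remaining terms are $O((\det Y)^{k/2}e^{-c'y_d})$.

A theta kernel for $G_n\times H_t$ is bounded by $(\det Y)^{(2t+1)/4}\sum_x|\varphi(h^{-1}xb)|$. On $\mathfrak S$ this sum is $O(\|h\|^C)$ for some $C$. Its part with $(x_1,\dots,x_d)\neq0$ is $O(y_d^{-1}\|h\|^C)$. Cusp forms on $H_t$ decrease rapidly, so $\Theta^{ij}_\mu\ll(\det Y)^{(2t+1)/4}$. Discarding the terms with $(x_1,\dots,x_d)\neq0$ introduces an error which is smaller than this bound by a factor $y_d^{-1}$.

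Now $\frac{2t+1}4+\frac k2=\frac{m+1}2$, and
\[ \prod_{l\leq d}y_l^{(m+1)/2-(n+1-l)}=\prod_{l<d}(y_l/y_{l+1})^{-l(d-l)/2}. \]
Powers of $y_{d+1},\dots,y_n$ are absorbed by the exponential. This gives the bound for $\eta$ and the error term.

It remains to identify the main term. At the points $n(X)m(b)$, the derivative $X_{ij}\log u$ is a fixed nonzero constant if $i=j\leq d$, and is zero otherwise. For $i\leq d$, the polynomial $q_i^2$ is the Gram determinant of the $z_l$ with $l\neq i$. By (F3), the restriction of $\varphi^{ii}$ to $x_1=\dots=x_d=0$ is a nonzero multiple of $\varphi^{(2r)}$, the same for each $i$. So the main term of $\Theta^{ii}$ is that multiple of $u^{(2t+1)/4}f''$, again placed in the components with $\mu_1=\dots=\mu_d=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:length}]
Let $P\subset\Sp_{2n}$ be the standard parabolic with Levi factor $\GL_d\times\Sp_{2r}$. Choose a fundamental domain $\mathfrak F$ for $P(\bZ)$ which satisfies all the inequalities defining $\mathfrak S$ except $y_d\gg y_{d+1}$. The function
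\[ \operatorname{ht}(\tau)=\max_{\gamma\in\Sp_{2n}(\bZ)}\log u(\gamma\tau) \]
on $\mathcal A_n$ is Lipschitz, proper and bounded below. By reduction theory, for large $C$ the set $\mathfrak F'=\mathfrak F\cap\{y_d>Cy_{d+1}\}$ injects into $\mathcal A_n$, and $\operatorname{ht}=\log u$ on it. The complement of its image is covered by a part of $\mathfrak S$ on which $y_d/y_{d+1}$ is bounded.

With respect to $\prod dy_l/y_l$, the function $W$ is integrable on that part of $\mathfrak S$, and $y_d^{-1}W$ is integrable on all of $\mathfrak S$. The function $W$ is also integrable on $(\mathfrak F\smallsetminus\mathfrak F')\cap\{u\geq1\}$. Indeed, there $\log y_d$ ranges over an interval whose length is at most linear in $\log y_{d+1}$ and the $\log(y_l/y_{l+1})$ with $l<d$. The main term in Lemma \ref{lm:asymptotics} is $O(\delta W)$ on all of $\mathfrak F$.

Let $\vartheta$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Apply Lemma \ref{lm:divergence} to $\chi=\vartheta(\operatorname{ht}/A)$, with $A$ large. The gradient of $\chi$ is $O(1/A)$, so every integrable piece contributes $O(1/A)$. We are left with
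\[ 0=\frac{c_1}A\int_{\mathfrak F}\vartheta'\Bigl(\frac{\log u}A\Bigr)\,u^{(m+1)/2}\sum_\mu\bigl(f''_\mu\overline{f_\mu}\bigr)(\tau_2)+O(1/A). \]
The modulus character of $P$ is $u^{(m+1)/2}$. So the measure on $\mathfrak F$ is the product of $u^{-(m+1)/2}\,d\log u$, the invariant measure in $\tau_2$, and a measure of finite mass in the other variables. The integral over $\log u$ gives $\int\vartheta'=-1$. The first term is therefore a nonzero multiple of $\langle f'',f\rangle$, independent of $A$. Letting $A\to\infty$ contradicts the choice of $f'$.
\end{proof}

\begin{Prop}\label{prop:vanishing}
Consider a chain of length $n$ and rank $r$.
\begin{enumerate}
\item If $n>r$ and $n+r\geq18$, then $L(n-\frac{19}2,\pi)=0$ for every $\pi$ occurring in the chain.
\item If $n\geq12$, then $r\leq17-n$.
\end{enumerate}
\end{Prop}
\begin{proof}
In (1), the integer $t=n+r-10$ satisfies $t\geq t_r$. By Proposition \ref{prop:length} it also satisfies $t<t(\pi)$. So $L(s,\pi)$ vanishes at $s_t=n-\frac{19}2$. If $n\geq12$, Proposition \ref{prop:parameters} shows that $r<n$ and that this value is nonzero. This gives (2).
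\end{proof}

\subsection{Proof of the main result}
The Baily--Borel boundary of $\cF_{2\ell}$ has dimension one, and $\lambda$ is ample on the compactification. So two general members of a large multiple of $\lambda$ meet in a complete subvariety of $\cF_{2\ell}$ of dimension $17$. Integration over it, suitably scaled, is a linear form $\epsilon$ on $\CH^{17}(\cF_{2\ell})_\bQ$ with $\epsilon(\lambda^{17})=1$. It factors through cohomology. The next formula is a version of Kudla's volume formula; here it follows from uniqueness.

\begin{Lemma}\label{lm:eisenstein}
For $n\leq17$ we have $\epsilon(\lambda^{17-n}\phi_n(\varphi_\mu))=(-1)^nE_{n,\mu}(\cdot,10)$.
\end{Lemma}
\begin{proof}
The space $V$ has dimension $21$ and Witt index $2$, and $21-2>n+1$. So the theta integral of $\varphi^{(n)}\otimes\varphi$ over $[H_{10}]$ converges for all $\varphi\in\cS(V(\bA_f)^n)$. By the Siegel--Weil formula (see \cite{GQT} and the references there), it is the value $\mathcal E_n(\varphi)$ at $t=10$ of the associated Eisenstein series.

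This description shows that $\mathcal E_n$ is equivariant. It takes values in $\mathcal H_n$, because at $t=10$ the archimedean section is killed by $\fp^-$. The constant term of $\mathcal E_n(\varphi)$ along the parabolic with Levi factor $\GL_1\times G_{n-1}$ has two terms, with the distinct exponents $k$ and $n+1-k$. A holomorphic form has only the first exponent, and the corresponding term is $\mathcal E_{n-1}(\varphi(0,\cdot))$.

So the $\mathcal E_n$ form a chain of length $17$, with $\mathcal E_0=1$. Subtract from it the chain of $-\epsilon$. The difference has $\bF_0=0$. By Proposition \ref{prop:vanishing}(2), all its $\bF_n$ vanish.
\end{proof}

\begin{theorem}\label{thm:main}
For every $\ell$, the map $z$ is injective on $S_r$ for $r\leq8$. For every $n$,
\[ R^n_\bC=C^n\oplus\sN^n_\bC,\qquad C^n=\bigoplus_{0\leq r\leq\min(n,17-n)}\lambda^{n-r}P^r,\qquad \sN^n_\bC=\sum_{18-n\leq r\leq n}\lambda^{n-r}P^r .\]
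Moreover $\sN^n=0$ unless $n\in\{9,10,11\}$.
\end{theorem}
\begin{proof}
At first let $C^n$ denote the sum in the statement, which is not yet known to be direct. For $n\leq8$ we have $R^n_\bC=C^n$ by Lemma \ref{lm:generators}. For $n\geq12$ the same lemma and Proposition \ref{prop:vanishing}(2) show that a linear form vanishing on $C^n$ vanishes on $R^n$. So again $R^n_\bC=C^n$. In particular $R^{18}=R^{19}=0$, and $\epsilon$ identifies $R^{17}$ with $\bQ$.

Let $f\in S_r$ and $f'\in S_{r'}$ with $r+r'\leq17$. By \eqref{eq:product} and Lemma \ref{lm:eisenstein},
\[ \epsilon\bigl(\lambda^{17-r-r'}z(f)\overline{z(f')}\bigr)=\pm\int_{[G_r\times G_{r'}]}\sum_{\mu,\mu'}E_{r+r',(\mu,\mu')}(\iota(g,g'),10)\,\overline{f_\mu(g)}\,f'_{\mu'}(g'). \]
This vanishes if $r\neq r'$. Indeed, a Lagrangian in the sum of two symplectic spaces of different dimensions meets the larger one, so every orbit in the unfolding is killed by cuspidality. If $r=r'\leq8$, the integral is $B_{10}(f',f)$. Here $s_{10}\geq5/2$, so this form is nondegenerate by Propositions \ref{prop:parameters} and \ref{prop:doubling}.

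It follows that $z$ is injective on $S_r$ for $r\leq8$, that the sum $C^n$ is direct, and that $C^n$ pairs perfectly with $\overline{C^{17-n}}$. By Lemma \ref{lm:generators}, $R^{17-n}_\bC$ is spanned by the spaces $\lambda^{17-n-r'}\overline{P^{r'}}$ with $r'\leq17-n$. So $\lambda^{n-r}P^r\subset\sN^n_\bC$ for $r\geq18-n$. These spaces and $C^n$ together span $R^n_\bC$, and $C^n\cap\sN^n_\bC=0$. This gives the decomposition, and the first paragraph gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{explicit}]
We have $\dim C^n=b_n$, and $\lambda^{17-2n}C^n=C^{17-n}$ for $n\leq8$. Since $\epsilon$ factors through cohomology, a homologically trivial class lies in $\sN^*$. Theorem \ref{main} follows.

The sum in Theorem \ref{explicit}(1) equals $-\epsilon(x\cdot Z(T',\mu'))$, by \eqref{eq:product} and Lemma \ref{lm:eisenstein}. So that assertion restates $\sN^n=0$. For (2), the map $\xi\mapsto(\xi\phi_n(\varphi_\mu))_\mu$ embeds the dual of $R^n_\bC$ in $M_n^0$. The Siegel operator $M^0_n\to M^0_{n-1}$ has kernel $S_n$, so $\dim M^0_n\leq\sum_{r\leq n}\dim S_r$. For $n\leq8$ this sum is $\dim R^n$, and the embedding is onto.
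\end{proof}

\section{The middle codimensions and K3 surfaces of degree two}\label{sec:cases}
We finish by recording what the method says about $\sN^*$, and by comparing Theorem \ref{main} with the known computation for $\ell=1$.

\subsection{The cases $n=9,10,11$}
\begin{Prop}\label{prop:middle}
The following hold for every $\ell$.
\begin{enumerate}
\item We have $\sN^9_\bC=P^9$, so $b_9\leq\dim R^9\leq b_9+\dim S_9$.
\item The space $\sN^{10}_\bC$ is spanned by $P^{10}$ and the spaces $\lambda^{10-r}z(S_r[\pi])$ with $r\in\{8,9\}$ and $L(\frac12,\pi)=0$.
\item The space $\sN^{11}_\bC$ is spanned by the spaces $\lambda^{11-r}z(S_r[\pi])$ such that $7\leq r\leq11$ and the parameter of $\pi$ contains $\Delta_{17}[3]$.
\end{enumerate}
\end{Prop}
\begin{proof}
Theorem \ref{thm:main} gives (1), and shows that the spaces listed in (2) and (3) lie in $\sN^n_\bC$. Suppose that a linear form kills these spaces and $C^n$, but not $R^n$. By Lemma \ref{lm:generators}, its chain has rank $r\geq18-n$, and no $\pi$ occurring in it is on the list. If $r<n$, this contradicts Propositions \ref{prop:vanishing}(1) and \ref{prop:parameters}(3). If $r=n=11$, it contradicts Proposition \ref{prop:parameters}(2). If $r=n=10$, every $\pi$ is on the list.
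\end{proof}

Our argument does not decide which of these classes are nonzero. Codimension $10$ is the arithmetic middle dimension of $\cF_{2\ell}$. There Kudla's program predicts that the answer depends on the central derivatives $L'(\frac12,\pi)$, as it does for Heegner points.

\subsection{The case $\ell=1$}
By \cite{COP}, the Chow ring of $\cF_2$ is tautological, with Betti numbers
\[ 1,\,2,\,3,\,5,\,6,\,8,\,10,\,12,\,13,\,14,\,12,\,10,\,8,\,6,\,5,\,3,\,2,\,1 .\]
This has the shape required by Theorem \ref{main}, with $\dim\sN^9=1$, $\sN^{10}=\sN^{11}=0$, and
\[ (\dim S_0,\dots,\dim S_8)=(1,1,1,2,1,2,2,2,1). \]
As a check, one can count the level one parameters with infinitesimal character $\pm(k-1),\dots,\pm(k-r)$. In motivic weight $19$ the list (B) acquires two more members, $\Delta_{19}$ and $\Delta_{19,7}$. For $r=0,\dots,8$ the count gives exactly the nine numbers above. For $r=9$ there is the single parameter $\Delta_{11}[9]$, matching the one class by which duality fails on $\cF_2$.

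\end{document}
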